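\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{geometry}
\def\ord{\operatorname{ord}}
\def\len{\operatorname{len}}
\def\tr{\operatorname{tr}}
\def\Hom{\operatorname{Hom}}
\def\Gal{\operatorname{Gal}}
\def\Sel{\mathrm{Sel}}
\def\Fr{\mathrm{Fr}}
\def\pr{\mathrm{pr}}
\def\N{\mathrm{N}}
\def\BA{\mathbf{A}}
\def\BQ{\mathbf{Q}}
\def\BZ{\mathbf{Z}}
\def\BT{\mathbf{T}}
\def\BV{\mathbf{V}}
\def\bs{\mathbf{s}}
\def\bw{\mathbf{w}}
\def\bn{\mathbf{n}}
\def\bff{\mathbf{f}}
\def\CO{\mathcal{O}}
\def\CG{\mathcal{G}}
\def\CL{\mathcal{L}}
\def\CR{\mathcal{R}}
\def\CX{\mathcal{X}}
\def\CZ{\mathcal{Z}}
\def\p{\mathfrak{p}}
\def\fP{\mathfrak{P}}
\def\fQ{\mathfrak{Q}}
\def\fl{\mathfrak{l}}
\def\m{\mathfrak{m}}
\def\sE{\mathsf{E}}
\def\se{\mathsf{e}}
\newcommand{\mat}[4]{\left[\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right]}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
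\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Anticyclotomic exceptional zeros for Hilbert modular forms\\ of arbitrary weight and rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the anticyclotomic $p$-adic $L$-function of a Hilbert modular form with a non-critical refinement, which need not be ordinary. We prove the exceptional zero formula in all even weights. We also show that the order of vanishing is at least $2r+2\max(h^+,h^-)$, where $r$ counts the exceptional primes and $h^\pm$ are Selmer ranks. Nothing is assumed about the residual Galois representation.
\end{abstract}

\section{Introduction}

\subsection{Exceptional zeros in the anticyclotomic setting}

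A $p$-adic $L$-function has an exceptional zero when the multiplier in its interpolation formula vanishes \cite{MTT}. Bertolini and Darmon \cite{BD96} formulated the anticyclotomic conjectures for an elliptic curve over $\BQ$. Suppose that the sign of the functional equation over the imaginary quadratic field is $+1$ and that $p$ splits in this field. They predict the order of vanishing
$$2r+2\max(h^+,h^-).$$
Here $h^+$ and $h^-$ are the ranks of the curve and of its quadratic twist, and $r$ is $1$ or $0$ according as the reduction at $p$ is split multiplicative or not. For $r=1$ they computed the second derivative in \cite{BD99}.

Now let $F$ be a totally real field. Xie \cite[Theorems 1.2 and 1.3]{Xie} considered an ordinary Hilbert newform of parallel weight $2$, an odd $p$, and the compositum $K$ of $F$ with an imaginary quadratic field in which $p$ splits. Under conditions on the level he proved
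\begin{equation}\label{eq:xie}
L_p(\bs)=\mathscr P^2\prod_{\p\in J_1}\Big(\sum_\sigma s_\sigma\CL_{\p,\sigma}\Big)^2+(\text{terms of degree}>2r).
\end{equation}
In this formula $\bs=(s_\sigma)$ consists of $[F:\BQ]$ variables, $J_1$ is the set of exceptional primes, $r=\sharp J_1$, and the $\CL_{\p,\sigma}$ are $L$-invariants. The number $\mathscr P$ is a toric period, whose square is the central $L$-value up to a period and local factors. For related results in weight $2$ see \cite{Mol,BG,HM}. Higher weights are treated in \cite{BDIS} for $F=\BQ$, and in \cite{BDJ} for the cyclotomic variable.

Xie's theorem has two limitations. First, a form is never ordinary at an exceptional prime unless its weights at that prime are $2$. Second, when the central value vanishes, (\ref{eq:xie}) does not detect the rank. Bounds involving the rank come from the main conjecture \cite{BD05}. For Hilbert modular forms its Euler system divisibility is proved in \cite{Lon,VO,Wang,Xie19}, under ordinarity and hypotheses on the residual representation. For $F=\BQ$ see also \cite{DI,Swe}.

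\subsection{Main results}

Let $p$ be any prime, and let $K/F$ be any CM extension in which the primes above $p$ split. Let $\pi$ be a cuspidal automorphic representation of $\mathrm{GL}_2$ over $F$, with trivial central character and even weights $k_\sigma\ge2$, which transfers to a totally definite quaternion algebra containing $K$. As in \cite{Xie}, each $\pi_\p$ with $\p|p$ is unramified or unramified special. The level away from $p$ is arbitrary.

We choose a $U_\p$-eigenvalue $\alpha_\p$ of $\pi_\p$ for each $\p|p$, and assume that this refinement is \emph{non-critical} (Definition \ref{def:nc}). This holds for ordinary refinements. More generally it holds if, for each $\p$,
\begin{equation}\label{eq:slope}
\alpha_\p^2\ne\N\p\qquad\text{and}\qquad \ord_\p\alpha_\p+\sum_{\sigma\in\Sigma_\p}\frac{k_\sigma-2}{2}<\min_{\sigma\in\Sigma_\p}(k_\sigma-1).
\end{equation}
For example, (\ref{eq:slope}) holds in every weight when $\pi_\p$ is special and $F_\p=\BQ_p$.

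Let $\nu$ be a ring class character of $K$ of finite order. Let $J_1$ be the set of primes $\p=\fP\bar\fP$ above $p$ such that $\pi_\p$ is special, $\nu$ is unramified at $\fP$, and $\nu(\fP)=\alpha_\p$. Put $r=\sharp J_1$. We assume that $\pi$ has no complex multiplication, which is automatic when $r\ge1$.

Let $V$ be the self-dual Galois representation of $\pi$, and let $\eta$ be the quadratic character of $K/F$. Put
$$h=\dim H^1_f(K,V\otimes\nu),\qquad h^+=\dim H^1_f(F,V),\qquad h^-=\dim H^1_f(F,V\otimes\eta).$$
The function $L_p(\bs)$, centred at $\nu$, and the toric period $\mathscr P$ are defined in Section \ref{ss:Lp}. The Fontaine--Mazur invariants $\CL_{\p,\sigma}$ and the regulator $\mathrm{Reg}(\bs)$ of the extended Selmer group are defined in Section \ref{sec:selmer}. The regulator is a homogeneous polynomial of degree $2r+h$.

\begin{thm}\label{thm:A}
Under these assumptions the following hold.
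\begin{enumerate}
\item[(a)] $\ord_{\bs=0}L_p(\bs)\ge 2r+h$.
\item[(b)] If $\nu=1$, then $\ord_{\bs=0}L_p(\bs)\ge 2r+2\max(h^+,h^-)$.
\item[(c)] The exceptional zero formula $(\ref{eq:xie})$ holds.
\item[(d)] There is a constant $C$ such that $L_p(\bs)=C\cdot\mathrm{Reg}(\bs)+(\text{terms of degree}>2r+h)$.
\end{enumerate}
\end{thm}

In the setting of \cite{Xie}, part (b) raises the bound $2r$ to the value predicted by Bertolini and Darmon. Part (c) extends Xie's formula to all even weights and to non-ordinary forms. For the equality of automorphic and Fontaine--Mazur invariants in weight $2$ see \cite{GR}. Note that restricting (\ref{eq:xie}) to a line gives the factor $(2r)!$ in the $2r$-th derivative, where \cite[Theorem 1.2]{Xie} has $(r!)^2$.

All four parts come from a result in which the weight also varies. Let $\CX$ be a small polydisc with $[F:\BQ]$ weight coordinates $\bw$ and the coordinates $\bs$. There is a function $\Theta$ on $\CX$ with $L_p(\bs)=\Theta(0,\bs)^2$, and the Selmer complex over $\CX$ is represented by a square matrix $u$.

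\begin{thm}\label{thm:B}
$\det u$ divides $\Theta^2$ in $\CO(\CX)$.
\end{thm}

\begin{rem}
One would like equality in (b), and the opposite divisibility in Theorem \ref{thm:B} for a good test vector. We prove neither. In particular we do not show that $C\ne0$.

Equality can fail on the line $s_\sigma=s$ used in \cite[Theorem 1.2]{Xie}. Take $p=11$, $F=\BQ(\sqrt5)$, $K=F(\sqrt{-7})$, and the base change of $X_0(11)$. Every value interpolated on this line has a factor $L(X_0(11)/\BQ(\sqrt{-7}),\chi,1)$ of sign $-1$. So the restriction to the line is zero.
\end{rem}

\subsection{Strategy}

We raise the level of the whole family at one prime and use CM points on the resulting Shimura curve, as in \cite{BD05}. Following Nekov\'a\v r \cite{Nek12}, we replace multiplicity one by the argument of \cite{BLR}. Following Sweeting \cite{Swe}, we take Kolyvagin derivatives on this curve and pass to a limit along an ultrafilter, so that bounded errors disappear. Ultrafilters are also used for Heegner classes in \cite{UK}.

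The main difficulty is the local condition at $p$. For a non-ordinary form it is given by a triangulation, which congruences modulo $p^n$ do not obviously respect. We show, using a theorem of T.~Liu, that the limit classes are de Rham at a dense set of points of high weight. This forces the local condition away from a subset of codimension $2$, which contains the exceptional zeros. Such a subset does not affect divisibility.

To obtain (\ref{eq:xie}) we factor $\Theta$ on the subspace $\bw=-\bs$, as Greenberg and Stevens \cite{GS} do in the cyclotomic setting. Theorem \ref{thm:B} takes the place of their functional equation: it shows that the term of degree $2r$ does not depend on $\bw$.

Sections \ref{sec:forms} and \ref{sec:selmer} define $\Theta$ and $u$. Section \ref{sec:classes} constructs the cohomology classes. Theorem \ref{thm:B} is proved in Section \ref{sec:bound} and Theorem \ref{thm:A} in Section \ref{sec:final}.

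\subsection{Notations}

Let $E/\BQ_p$ be a large finite extension with integers $\CO$; we enlarge it freely. Let $\Sigma_F=\bigsqcup_{\p|p}\Sigma_\p$ be the set of embeddings $F\to E$. Put $F_p=F\otimes\BQ_p$ and $\CO_p=\CO_F\otimes\BZ_p$. Write $x^{\mathbf i}=\prod_\sigma\sigma(x)^{i_\sigma}$, and put $\bn=(k_\sigma/2-1)_\sigma$. The valuation $\ord_\p$, on $F_\p$ and on $E$, takes the value $1$ at a uniformizer $\varpi_\p$ of $F_\p$.

Frobenius elements and reciprocity maps are arithmetic. We write $\CR(\delta)$ for the rank one $(\varphi,\Gamma)$-modules of \cite{KPX}. Thus the Galois character corresponding to a unitary $\delta$ has module $\CR(\delta^{-1})$. We fix a complex conjugation $\tau\in G_F$.

\section{Modular forms and $p$-adic $L$-functions}\label{sec:forms}

\subsection{Anticyclotomic characters}

Put $H=\widehat K^\times/\widehat F^\times$. Then $\CG=H/K^\times$ is the Galois group over $K$ of the union $K^-$ of the ring class fields. The elements of $\Gal(K^-/F)$ outside $\CG$ have order $2$.

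We choose a prime $\fP$ above each $\p|p$. This identifies $F_p^\times=\prod K_\fP^\times$ with the $p$-component of $H$. For each $\sigma$ there is a unique continuous homomorphism $\log_\sigma:\CG\to E$ which equals $\log\circ\,\sigma$ on $\CO_p^\times$. For small $\bs$ put
$$\Psi=\nu\cdot\exp\Big(\sum_\sigma s_\sigma\log_\sigma\Big).$$

\subsection{$p$-adic modular forms on definite quaternion algebras}

Let $B\supset K$ be the definite quaternion algebra, and put $\widehat G=\widehat B^\times/\widehat F^\times$. We identify $B\otimes\BQ_p$ with $M_2(F_p)$ so that $a\in F_p^\times\subset H$ becomes $\mat a001$.

The tame level $U^p=\prod U_v$ is taken so small that some $U_v$ is torsion-free and $\nu$ is trivial on $Z=H\cap U^p$. Let $\Sigma$ be a finite set of primes of $F$ containing those above $p$. We require that outside $\Sigma$ both $K$ and $B$ are unramified, and that $U_v$ comes from a maximal order containing $\CO_{K_v}$.

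For $v\notin\Sigma$, Frobenius has characteristic polynomial $X^2-a_vX+\N v$ on $V$, where $a_v$ is the eigenvalue of $T_v$. We use two standard facts (see \cite[\S12.4]{Nek06}, \cite{Nek12,Sai,Ski}).
\begin{itemize}
\item[(V1)] The Zariski closure of the image of $G_F$ contains $\mathrm{SL}_2$.
\item[(V2)] $V$ satisfies local-global compatibility at every prime and is pure of weight $-1$. Hence $H^0(K_v,V\otimes\nu^{\pm1})=0$ for $v\nmid p$, and $D_{\rm cris}(V\otimes\nu^{\pm1})^{\varphi=1}=0$ at the primes above $p$.
\end{itemize}

Let $\kappa$ be a character of $\CO_p^\times$ with values in an affinoid algebra. The upper triangular Iwahori subgroup acts on locally analytic distributions on $\CO_p$ by
$$\int f\,d(\gamma\mu)=\int\kappa\Big(\frac{(cx+d)^2}{\det\gamma}\Big)f\Big(\frac{ax+b}{cx+d}\Big)d\mu,\qquad\gamma=\mat abcd.$$
An \emph{overconvergent form} of weight $\kappa$ is a distribution valued function $\Phi$ on $B^\times\backslash\widehat G/U^p$ with $\Phi(g\gamma)=\gamma^{-1}\Phi(g)$. For $a\in\CO_p\cap F_p^\times$ define $U_a$ by
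\begin{equation}\label{eq:U}
\int f\,d(U_a\Phi)(g)=\sum_{b\bmod a}\int f(ax+b)\,d\Phi\big(g\mat ab01\big).
\end{equation}
If $a$ is a unit, then $U_a=\kappa(a)$. For $\kappa(x)=x^\bn$, restriction to polynomials of degree at most $2\bn$ maps overconvergent forms to classical forms of weight $(k_\sigma)$. The refinement gives the $U_a$-eigenvalues $\alpha_0(a)=a^\bn\prod_\p\alpha_\p^{\ord_\p a}$.

\begin{defn}\label{def:nc}
The refinement is \emph{non-critical} if the following hold.
\begin{enumerate}
\item $\alpha_\p^2\neq\N\p$ for each $\p|p$.
\item At every tame level, the above map is bijective on the generalized eigenspaces of $(a_v,\alpha_0)$.
\item For each $\p|p$, the module $D^\dagger_{\rm rig}(V|_{G_{F_\p}})$ has $\CR(\alpha_0^{-1})$ as a quotient.
\end{enumerate}
\end{defn}

Under (\ref{eq:slope}), the second condition is the classicality theorem and the third follows from weak admissibility.

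Fix any classical eigenform $\phi$ with eigenvalues $(a_v,\alpha_0)$. Write $\kappa(x)=x^\bn\exp(\sum w_\sigma\log\sigma x)$.

\begin{prop}\label{prop:family}
Over a small polydisc in the variables $\bw$, the form $\phi$ lifts to an overconvergent eigenform $\Phi$, with eigenvalues $(a_v,\boldsymbol\alpha)$. There is a family $(\rho,\BV)$ of Galois representations with traces $a_v$ and cyclotomic determinant. For each $\p|p$ there is an exact sequence
\begin{equation}\label{eq:tri}
0\to D^+\to D^\dagger_{\rm rig}(\BV|_{G_{F_\p}})\to D^-\to0,\qquad D^+=\CR(\boldsymbol\alpha)(1),\quad D^-=\CR(\boldsymbol\alpha^{-1}).
\end{equation}
\end{prop}
\begin{proof}
Choose an idempotent in the Hecke algebra away from $p$ which cuts out a line in the transfer of $\pi$. It exists by new vector theory where $B$ splits, and by compactness where $B$ ramifies. By non-criticality it cuts out a line in the overconvergent generalized eigenspace.

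The forms of bounded slope are locally a finite projective module over weight space, compatibly with specialization \cite{Buz}. So the line spreads to a Hecke stable summand of rank one. Linear combinations of its translates away from $p$ give $\Phi$.

The traces $a_v$ come from a pseudo-representation. Near $\bw=0$ this is a representation, because $V$ is absolutely irreducible. Finally, the triangulation at a regular non-critical point extends to a neighbourhood \cite{LiuR}, \cite[\S6.3]{KPX}.
\end{proof}

\subsection{Anticyclotomic $p$-adic $L$-functions}\label{ss:Lp}

Define functions of $(\bw,\bs)$ by
$$\bff(g)=\int_{\CO_p^\times}\boldsymbol\alpha(x)\Psi(x)\,d\Phi(g),\qquad\Theta=\sum_{t\in\CG/Z\CO_p^\times}\Psi(t)\bff(t).$$
The finite sum is well defined, because
\begin{equation}\label{eq:equiv}
\bff(ga)=\Psi(a)^{-1}\bff(g)\qquad(a\in\CO_p^\times).
\end{equation}
We put $L_p(\bs)=\Theta(0,\bs)^2$.

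This is the usual construction. When the integrand is locally a polynomial of degree at most $2\bn$, the sum is a toric period of a classical form in the transfer of $\pi$. By Waldspurger's formula \cite{Wald}, its square is a central value of the $L$-function of $\pi_K\otimes\Psi$, up to a period and local factors.

In the ordinary case of weight $2$, (\ref{eq:U}) shows that $\Phi(g)$ gives mass $\alpha_0(a)^{-1}\phi(g\mat ab01)$ to $b+a\CO_p$. So $\Theta(0,\bs)$ is the limit, as $a\to0$, of
$$\alpha_0(a)^{-1}\sum_{t\in\CG/Z(1+a\CO_p)}\Psi(t)\,\phi\big(t\mat a101\big).$$
For the test vector of \cite{Xie}, this is his function $\mathscr L_{J_p}$ up to a non-zero constant.

On the subspace $\bw=-\bs$ we have $\boldsymbol\alpha\Psi(x)=x^\bn$ for $x\in\CO_{F_\p}^\times$ and $\p\in J_1$. There we define $\bff^*$ and $\Theta^*$ like $\bff$ and $\Theta$, except that for $\p\in J_1$ we integrate $x^\bn$ over all of $\CO_{F_\p}$. Put $\mathscr P=\Theta^*(0)$. This is the toric period of a classical form which is new at the primes of $J_1$. In \cite{Xie} it corresponds to $\mathscr L_{J_p\setminus J_1}(0)$.

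\begin{lem}\label{lem:improved}
On $\bw=-\bs$ we have $\Theta=\Theta^*\prod_{\p\in J_1}\big(1-\varpi_\p^\bn\,(\boldsymbol\alpha\Psi)(\varpi_\p)^{-1}\big)$.
\end{lem}
\begin{proof}
By (\ref{eq:U}), the part of the integral $\bff^*(g)$ on which $\varpi_\p$ divides $x$ equals $\boldsymbol\alpha(\varpi_\p)^{-1}\varpi_\p^\bn\bff^*(g\varpi_\p)$. Substitute $t\mapsto t\varpi_\p^{-1}$ in the sum, and repeat for each $\p\in J_1$.
\end{proof}

Divide the coordinates $\bw,\bs$ by a large power of $p$. Let $\BA$ be the ring of formal power series over $\CO$ in the new coordinates, with maximal ideal $\m$. If the power is large enough, then after scaling $\phi$ we have:
\begin{itemize}
\item[(A1)] $\Psi$ and $\bff$ are continuous with values in $\BA$, and $\BV$ comes from a representation on $\BT=\BA^2$.
\item[(A2)] $\rho(\BA[G_F])\supset cM_2(\BA)$ for some power $c$ of $p$.
\item[(A3)] For a fixed $v_1\notin\Sigma$ split in $K$, the eigenvalue $\se$ of $\sE=T_{v_1}^2-(\N v_1+1)^2$ is a unit of $\BA[1/p]$.
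\item[(A4)] Every fibre of $\BV$ is absolutely irreducible on every open subgroup of $G_F$.
\end{itemize}
For (A4), note that a fibre violating it satisfies $\tr\rho([g^{60},g'^{60}])=2$ for all $g,g'$. By (V1) this identity fails at the origin.

We let $\CX$ be a closed polydisc around $0$ in the generic fibre of $\BA$, and shrink it when necessary.

\section{$L$-invariants and Selmer complexes}\label{sec:selmer}

\subsection{Local cohomology}

The cohomology of a family of $(\varphi,\Gamma)$-modules is a perfect complex and commutes with base change. It satisfies Tate duality and the Euler characteristic formula, and it extends Galois cohomology. Moreover $H^0(\CR(\delta^{-1}))\ne0$ exactly when $\delta=x^{\mathbf i}$ with $\mathbf i\ge0$. For all this see \cite{KPX}.

For a prime $\fQ|p$ of $K$, let $\delta_\fQ$ be the character $\boldsymbol\alpha\Psi$ of $K_\fQ^\times=F_\p^\times$. Then $D^-\otimes\Psi=\CR(\delta_\fQ^{-1})$ at $\fQ$. At the origin, purity shows that $\delta_\fQ=x^\bn$ exactly when $\p\in J_1$. Let $\CZ\subset\CX$ be the locus where $\delta_\fQ=x^\bn$ for some $\fQ$.

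\begin{lem}\label{lem:codim}
For small $\CX$, the fibres of each $\CR(\delta_\fQ^{-1})$ outside $\CZ$ have $H^0=H^2=0$. The locus $\CZ$ has codimension at least $2$.
\end{lem}
\begin{proof}
The valuation of $\delta_\fQ(\varpi_\p)$ is constant near $0$. Only finitely many characters with this valuation have $H^0\ne0$ or $H^2\neq0$, and only $x^\bn$ can occur at the origin. This gives the first assertion.

The locus $\delta_\fQ=x^\bn$ lies in the proper linear subspace $w_\sigma\pm s_\sigma=0$ $(\sigma\in\Sigma_\p)$, where the sign depends on $\fQ$. We show that it is not the whole subspace. Take $\bs=\mp\bw$, with the $w_\sigma$ large and sufficiently divisible integers. The slope is then small, so the form is classical and is not special at $\p$. Hence the smooth part of $\boldsymbol\alpha(\varpi_\p)$ has complex absolute value $\N\p^{1/2}$. The smooth part of $\Psi$ is unitary. So the smooth part of $\delta_\fQ$ is non-trivial.
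\end{proof}

Let $\p\in J_1$. At $\bw=0$ the sequence (\ref{eq:tri}) has a class $e_\p\in H^1(\CR(x^{2\bn})(1))$. Its cup product with $l\in\Hom_{\rm cont}(F_\p^\times,E)=H^1(\CR)$ lies in the line $H^2(\CR(x^{2\bn})(1))$. Since $V$ is not crystalline at $\p$, we have $\ord_\p\cup\,e_\p\ne0$; see \cite[\S1.3]{Ding}.

\begin{defn}
Define $\CL_\p(l)$ by $l\cup e_\p=\CL_\p(l)\,\ord_\p\cup\,e_\p$, and put $\CL_{\p,\sigma}=\CL_\p(\log_\sigma|_{K_\fP^\times})$.
\end{defn}

For a Tate curve with period $q$ one has $\CL_\p(l)=l(q)/\ord_\p(q)$. Let $l=\partial\log\boldsymbol\alpha/\partial w_\sigma$ at $0$. The obstruction to deforming $e_\p$ in the direction $w_\sigma$ is $\pm2\,l\cup e_\p$, and (\ref{eq:tri}) is such a deformation. This gives the formula of Colmez, Greenberg and Stevens:
\begin{equation}\label{eq:CGS}
\CL_\p\big(\partial\log\boldsymbol\alpha/\partial w_\sigma\big|_{0}\big)=0.
\end{equation}

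\subsection{The Selmer complex}

By (V2), $\BV\otimes\Psi$ has no local cohomology at the origin for $v\in\Sigma$, $v\nmid p$. We shrink $\CX$ so that this holds everywhere. Following \cite{Nek06,Pot} put
$$C^\bullet=\mathrm{Cone}\Big(R\Gamma(G_{K,\Sigma},\BV\otimes\Psi)\to\bigoplus_{\fQ|p}R\Gamma(K_\fQ,D^-\otimes\Psi)\Big)[-1].$$
This is a perfect complex over $\CO(\CX)$, and it commutes with base change. Let $\widetilde H^i$ be the cohomology of its fibre at $0$.

\begin{prop}\label{prop:sel}
We have $\widetilde H^i=0$ for $i\ne1,2$ and $\dim\widetilde H^1=\dim\widetilde H^2=2r+h$. There is an exact sequence
\begin{equation}\label{eq:ext}
0\to\bigoplus_{\fQ|p}H^0(K_\fQ,D^-\otimes\nu)\to\widetilde H^1\to H^1_f(K,V\otimes\nu)\to0.
\end{equation}
\end{prop}
\begin{proof}
The vanishing follows from $H^0(K,V\otimes\nu)=0$ and $H^2(K_\fQ,D^-\otimes\nu)=0$. The global and the local terms both have Euler characteristic $-2[F:\BQ]$, so the two dimensions agree.

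It remains to show that the image of $H^1(K_\fQ,D^+\otimes\nu)$ is $H^1_f(K_\fQ,V\otimes\nu)$. The Hodge--Tate weights of $D^+$ are positive, so all its classes are de Rham \cite[\S1.2]{Ding}. The image therefore lies in $H^1_g$. By (V2), $H^1_g=H^1_f$ has dimension $[F_\p:\BQ_p]$. The image has dimension
$$[F_\p:\BQ_p]+\dim H^2(D^+\otimes\nu)-\dim H^0(D^-\otimes\nu).$$
The last two terms are both $1$ if $\p\in J_1$ and both $0$ otherwise.
\end{proof}

After shrinking $\CX$, the complex $C^\bullet$ is thus represented in degrees $1,2$ by a square matrix $u$ of size $2r+h$ with $u(0)=0$. Its linear part is the Bockstein map
$$\beta(\bw,\bs):\widetilde H^1\to\widetilde H^2.$$
We put $\mathrm{Reg}(\bs)=\det\beta(0,\bs)$, which is well defined up to $E^\times$. Through global duality, this Bockstein map defines the $p$-adic height pairing on the extended Selmer group \cite{Nek06,Ben}.

\section{Cohomology classes from Shimura curves}\label{sec:classes}

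\subsection{Limit cocycles}

Fix a non-principal ultrafilter on $\mathbf N$. Limits, and the words ``almost all $n$'', refer to it. The abstract group $G_K^*=G_K^{\mathbf N}$ acts on continuous representations of $G_K$ through $(g_n)\mapsto\lim g_n$. A \emph{limit cocycle} is a cocycle on $G_K^*$ of the form
$$z((g_n))=\lim z_n(g_n),$$
where the $z_n$ are continuous maps from $G_K$ to a fixed compact lattice.

Suppose that $z$ vanishes on a product $\prod C_n$ of non-empty sets. Then, modulo any given open submodule, $z_n$ vanishes on $C_n$ for almost all $n$. Otherwise we could choose a violating $g_n$ for almost all $n$. In the same way, $z_n$ is a cocycle modulo that submodule for almost all $n$.

A local Galois group $G_{K_v}$ is topologically finitely generated, so it has only finitely many cocycles with values in a finite module. Hence the restriction of $z$ to constant sequences in $G_{K_v}$ is a continuous cocycle, congruent to $z_n$ for almost all $n$. We call it the localization of $z$ at $v$.

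An \emph{auxiliary prime} is a sequence $\fl=(\fl_n)$ of primes outside $\Sigma$, inert in $K$, with $p^n\mid\N\fl_n+1$. In a decomposition group at each $\fl_n$ we choose a Frobenius element and a lift of a generator of tame inertia. This gives sequences $\Fr_\fl\in G_F^{\mathbf N}$ and $\gamma_\fl\in G_K^*$. Put $\varphi_\fl=\Fr_\fl^2$; it has trivial image in $\CG$.

For a finite set $S$ of auxiliary primes, we say that $z$ is \emph{unramified outside} $\Sigma\cup S$ if it vanishes whenever each $g_n$ lies in an inertia group outside $\Sigma\cup S_n$.

We fix once and for all an auxiliary prime $\ell$ as follows. Take increasing finite Galois extensions $M_n/F$ exhausting $\bar F$, where $M_n$ contains $K(\mu_{p^n})$ and trivializes $\BT/\m^n$. Let $\ell_n$ be unramified in $M_n$, with Frobenius $\tau$.

\subsection{Level raising}

In this subsection we fix $n$ and write $\ell$ for $\ell_n$. Change the invariants of $B$ at $\ell$ and at one real place. For a principal congruence subgroup $U_p\subset\mathrm{PGL}_2(\CO_p)$, let $X/F$ be the Shimura curve of the new algebra modulo its centre. Its level is $U^pU_p$ away from $\ell$, and the units of the maximal order at $\ell$. Let $J=\mathrm{Pic}^0X$, and let $\omega$ be the involution given by a uniformizer of the division algebra at $\ell$. Hecke operators act by pushing forward divisors.

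The geometric components of $X$ form a torsor under a group of exponent $2$. So $\sE$ kills $H^0$ and $H_0$ of $X_{\bar F}$, and it defines a morphism $X\to J$.

For $\fl\notin\Sigma$ inert in $K$, the group $H_\fl$ fixes the base vertex of the tree at $\fl$. It permutes the neighbours simply transitively through a cyclic quotient $\Delta_\fl$ of order $\N\fl+1$. Let $\varsigma_\fl\in B_\fl^\times$ move the base vertex to a neighbour.

We use the following standard facts; see \cite{Nek07} for the first two and \cite[\S1]{Nek12}, \cite{BD05} for the last two.
\begin{itemize}
\item[(S1)] $X$ has good reduction at $v\notin\Sigma\cup\{\ell\}$, and $T_v=\Fr_v+\N v\,\Fr_v^{-1}$ on $T_pJ$.
\item[(S2)] There are CM points $[g]\in X(K^-)$ for $g\in\widehat G$ with $g_\ell\in H_\ell$. They are compatible with Hecke correspondences away from $\ell$, and $t[g]=[tg]$ for $t\in\CG$. If $\fl\notin\Sigma\cup\{\ell\}$ is inert and $g_\fl\in H_\fl$, then $[g\varsigma_\fl]$ and $\Fr_\fl[g]$ have the same reduction above $\fl$.
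\item[(S3)] (\v Cerednik--Drinfeld.) Over $K_\ell$ the curve $X$ is a union of Mumford curves. Its dual graph has vertex set $(B^\times\backslash\widehat G/U^pU_p)\times\BZ/2$. Both $\Fr_\ell$ and $\omega$ act on the graph by the same involution, which on vertices is $(g,i)\mapsto(g,i+1)$. The adjacency operator is $T_\ell\,\omega$. The CM points can be normalized so that $[g]\in X(K_\ell)$ reduces to $(g,0)$.
\item[(S4)] Let $Y$ be the first homology of the graph. Then $J(K_\ell)=\Hom(Y,K_\ell^\times)/Y$, and $T_pJ$ is an extension of $Y\otimes\BZ_p$ by $T^t=\Hom(Y,\BZ_p(1))$. The component group $\Hom(Y,\BZ)/Y$ is the group of divisors on the graph, of degree $0$ on each connected component, modulo the image of the Laplacian. The valuation map from $J(K_\ell)$ to this group is induced by reduction of points.
\end{itemize}

\begin{prop}\label{prop:raise}
Let $Q$ be a finite $\BA/\m^n$-module, and let $f:B^\times\backslash\widehat G/U^pU_p\to Q$ satisfy $T_vf=a_vf$ for all $v\notin\Sigma$. There are $G_F$-equivariant maps
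$$\pr^1_f,\ \pr^2_f:T_pJ\to\BT\otimes Q=Q^2$$
with the following properties.
\begin{enumerate}
\item[(a)] They are linear in $f$, functorial in $Q$, and compatible with translation by $\mathrm{PGL}_2(\CO_p)$. They carry $T_v$ to $a_v$ for $v\notin\Sigma\cup\{\ell\}$.
\item[(b)] Let $\mathfrak d$ be a divisor supported on $X(K_\ell)$, of degree $0$ on each component. Then $\pr^j_f$ sends its Kummer class to a homomorphism $z^j:G_{K_\ell}\to(\BT\otimes Q)^{\tau=-1}$, and
$$z^1(\gamma_\ell)_1+z^2(\gamma_\ell)_2=\pm4c^5f(\text{reduction of }\mathfrak d).$$
\end{enumerate}
\end{prop}
\begin{proof}
View $f$ as a function on the vertices, independent of $i$. Both $a_\ell$ and $\N\ell+1$ vanish in $\BA/\m^n$, so the Laplacian kills $f$. Using $\gamma_\ell$ as a basis of $\BZ_p(1)$, we get from (S4) a map $\lambda_0:T^t\to Q$. It carries $T_v$ to $a_v$ and $\omega$ to $1$.

By (S3), $\Fr_\ell-\omega$ maps $T_pJ$ into $T^t$, and $\Fr_\ell=\N\ell\cdot\omega$ on $T^t$. So $\lambda=\lambda_0\circ(\Fr_\ell-\omega)$ extends $-2\lambda_0$. It factors through
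$$M=(T_pJ\otimes\BA/\m^n)/(T_v-a_v,\ \omega-1).$$

Define an anti-involution of $\BA[G_F]$ by $g^*=\det\rho(g)\,g^{-1}$. Let $\mathscr A$ be the quotient of $\BA[G_F]$ by the relations $x+x^*=\tr\rho(x)$. By (S1) and Chebotarev's theorem, $M$ is an $\mathscr A$-module.

We claim that $2c^4$ kills the kernel of $\rho$ on $\mathscr A$. Let $x$ be in the kernel. Then $x^*=-x$ and $(xy)^*=-xy$, so $y^*x=xy$ for all $y$. Therefore
$$y^*z^*x=xyz=z^*y^*x,$$
and every commutator kills $x$. By (A2) choose $e_{ij}$ such that $\rho(e_{ij})$ is $c$ times the $(i,j)$ matrix unit. The commutator $w=[e_{12},e_{21}]$ satisfies $w^*=-w$, so $2w^2=\tr\rho(w^2)=2c^4$. This proves the claim.

Now put
$$\pr^j_f(m)=2c^4\big(\lambda(e_{j1}m),\ \lambda(e_{j2}m)\big).$$
The element $e_{ji}g-\sum_k\rho(g)_{ik}e_{jk}$ lies in the kernel of $\rho$, so $\pr^j_f$ is equivariant. Likewise $\pr^1_f(m)_1+\pr^2_f(m)_2=2c^5\lambda(m)$. Part (a) is clear from the construction.

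For (b), lift the class of $\mathfrak d$ to $\Hom(Y,K_\ell^\times)$. The Kummer cocycle of the lift takes values in $T^t$, and its value at $\gamma_\ell$ is the valuation of the lift. On the image of $T^t$ in $M$, the element $\Fr_\ell$ acts as $-1$. Finally $G_{K_\ell}$ acts trivially on $\BT\otimes Q$, so coboundaries vanish.
\end{proof}

\subsection{The classes $\kappa_S$}

For each $n$ choose a level $U_p^{(n)}$ under which $\bff\bmod\m^n$ is invariant, with $U_p^{(n)}$ shrinking to $1$. We apply Proposition \ref{prop:raise} to this function. Fix $j\in\{1,2\}$, independent of $n$, and write $\pr$ for the resulting map. We suppress $n$ where possible.

Let $S$ be a finite set of auxiliary primes which, for each $n$, are distinct from one another and from $\ell$. Put $\varsigma_S=\prod_{\fl\in S}\varsigma_\fl$. Let $Z_S$ be the kernel of $Z\to\prod_{\fl\in S}\Delta_\fl$, and put $\CG_S=\CG/Z_S$. Since one $U_v$ is torsion-free, $Z\CO_p^\times$ embeds in $\CG$. Let $b$ be its index.

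For $t\in\CG$, the image of $t^b$ in $\CG_{\{\fl\}}/\CO_p^\times$ lies in $\Delta_\fl$, which is generated by $\gamma_\fl$. Its exponent defines a homomorphism $\chi_\fl:\CG\to\BZ/p^n$, unramified at $p$, with $\chi_\fl(\gamma_\fl)=b$. Adjoin variables $t_\fl$ with $t_\fl^2=0$, and put
$$\Psi_S=\Psi\prod_{\fl\in S}(1+t_\fl\chi_\fl).$$

Let $A_S$ be the set of maps $P:\CG_S\to J$ with $P(ta)=P(t)a$ for $a\in\CO_p^\times$. With the action $(gP)(t)=g(P(g^{-1}t))$, it is an abelian variety over $K$, a twist of a power of $J$. By (S2),
$$P_S(t)=\sE[t\varsigma_S]$$
is a $K$-rational point of $A_S$. By (\ref{eq:equiv}) the map
$$\Pi_S:T_pA_S\to(\BT/\m^n)\otimes\Psi_S,\qquad m\mapsto\sum_{t\in\CG_S/\CO_p^\times}\Psi_S(t)\,\pr(m(t))$$
is well defined, and it is $G_K$-equivariant.

Apply $\Pi_S$ to a Kummer cocycle of $P_S$, and take the limit in $n$. We get a limit cocycle $\kappa_S$ with values in $\BT\otimes\Psi_S$, where $\Psi_S$ now denotes the limit character of $G_K^*$. It is well defined up to a coboundary, and it is unramified outside $\Sigma\cup\{\ell\}\cup S$.

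The group $G_{K_\ell}$ has trivial image in $\CG_S$. So Proposition \ref{prop:raise} gives
\begin{equation}\label{eq:atell}
(\tau+1)\kappa_S(\varphi_\ell)=(\tau+1)\kappa_S(\gamma_\ell)=0.
\end{equation}
If $\kappa^1,\kappa^2$ denote $\kappa_\emptyset$ for the two choices of $j$, it also gives
\begin{equation}\label{eq:rec}
\kappa^1(\gamma_\ell)_1+\kappa^2(\gamma_\ell)_2=\pm4c^5\se\,\Theta.
\end{equation}

\subsection{The local condition at $p$}

Call $\xi=(\bw,\bs)\in\CX$ \emph{classical} if its coordinates are sufficiently divisible integers, with $w_\sigma$ large and $w_\sigma>2|s_\sigma|$. These points are Zariski dense.

\begin{lem}\label{lem:dR}
At a classical point $\xi$, the localization of $\kappa_S$ at any $\fQ|p$ is de Rham.
\end{lem}
\begin{proof}
We use the theorem of T.~Liu \cite{LiuT}. Let $T$ be a lattice in a representation of the Galois group of a $p$-adic field. Suppose that every $T/p^N$ is a subquotient of a lattice in a semistable representation, with Hodge--Tate weights in an interval independent of $N$. Then $T[1/p]$ is semistable.

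At $\xi$ the integrand defining $\bff$ is locally a polynomial of degree at most $2(\bn+\bw)$. So, for a small principal congruence subgroup $U_p$, the $U_p$-translates of $\bff_\xi$ span a lattice $L$ in an algebraic representation. The elements of $L$ are $\CO$-valued eigenfunctions.

Fix $N$ and take $n$ large. Let $X$ and $X'$ be the curves for $\ell_n$ of levels $U_p$ and $U_p^{(n)}$, and let $J'=\mathrm{Pic}^0X'$. The lattice $L$ defines a local system $\mathscr L$ on $X$, and $\mathscr L/p^N$ is trivial on $X'$. For a local system $\mathscr F$ on $X$ write $H_1(\mathscr F)=H^1(X_{\bar F},\mathscr F(1))$.

\emph{Step 1: descent to $X$.} By Proposition \ref{prop:raise}(a), the map $m\otimes f\mapsto\pr_f(m)\in\BT_\xi/p^N$ is defined on the source of the trace map
$$(T_pJ'\otimes L/p^N)_{U_p}\to H_1(\mathscr L/p^N).$$
By the Hochschild--Serre sequence, the kernel and cokernel of the trace map are subquotients of homology groups of $U_p/U_p^{(n)}$ with coefficients in $H_0(X'_{\bar F})\otimes L/p^N$. So $\sE$ kills them. It also kills the torsion of $H_1(\mathscr L)$, which comes from $H^0$ with finite coefficients. Thus $\se^3\pr$ factors through a Galois equivariant map
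$$\pr^\sharp:H_1(\mathscr L/p^N)\to\BT_\xi/p^N,$$
which vanishes on the image of the torsion of $H_1(\mathscr L)$.

\emph{Step 2: a geometric extension.} Let $W\subset X$ be the finite set of points $[t\varsigma_S]$. Pull back the Gysin sequence of the support of $\sE W$ along $\sE$. We get an extension of $G_K$-modules
$$0\to H_1(\mathscr L)\to\mathscr E\to H^0(W_{\bar F},\mathscr L)\to0.$$
With constant coefficients, the same construction on $X'$ computes the Kummer classes of the divisors $\sE[t\varsigma_S]$.

Put $Z'=\CO_p^\times\cap U_p$. By (\ref{eq:equiv}) and (S2), the element
$$\zeta=\sum_{t\in\CG_S/Z'}\Psi_S(t)\,([t\varsigma_S],\bff_\xi)\ \in\ H^0(W_{\bar F},\mathscr L/p^N)\otimes\Psi_S$$
is $G_K$-invariant. Gysin sequences commute with traces. So $\pr^\sharp$ sends the boundary of $\zeta$ to $\pm\se^3[\CO_p^\times:Z']$ times the $n$-th term of $\kappa_S$ modulo $p^N$.

The extension defined by this multiple of $\kappa_S$ is therefore obtained by pull-back and push-out from $(\mathscr E/\text{torsion})\otimes\Psi_S/p^N$. In particular it is a subquotient of
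$$\BZ/p^N\ \oplus\ \big((\mathscr E/\text{torsion})\oplus\BT_\xi\big)\otimes\Psi_S/p^N.$$

\emph{Step 3: uniform semistability.} The local system $\mathscr L[1/p]$ is de Rham \cite{LZ}. Hence so is its cohomology on an open curve \cite{DLLZ}, and so $\mathscr E[1/p]$ is de Rham at $\fQ$. Its Hodge--Tate weights are bounded in terms of $L$. We examine its constituents.

Those of $H_1(\mathscr L)[1/p]$ are attached to Hilbert modular forms with $U_p$-fixed vectors. By local-global compatibility \cite{Sai} they have finitely many inertial types, independently of $n$. On $H^0(W_{\bar F},\mathscr L)$, an open subgroup of inertia independent of $n$ acts through $Z'$ by algebraic characters.

A de Rham representation with semistable constituents is semistable. So $\mathscr E[1/p]$ is semistable over a finite extension of $K_\fQ$ which is independent of $n$ and $N$. We enlarge this extension so that $\BV_\xi$ and $\Psi_\xi$ are also semistable. The remaining factor of $\Psi_S/p^N$ is a finite unramified module, hence a quotient of an unramified lattice.

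Liu's theorem now applies to the extension defined by a fixed non-zero multiple of the localization of $\kappa_S$.
\end{proof}

\begin{prop}\label{prop:atp}
For each $\fQ|p$, the image of $\kappa_S$ in $H^1(K_\fQ,D^-\otimes\Psi_S)$ vanishes on $\CX\setminus\CZ$.
\end{prop}
\begin{proof}
The module $D^-\otimes\Psi_S$ is a successive extension of copies of $\CR(\delta_\fQ^{-1})$. By Lemma \ref{lem:codim}, its $H^1$ is a vector bundle on $\CX\setminus\CZ$ and commutes with base change there. So it suffices to prove the vanishing at classical points.

Let $D$ be the fibre of this module at a classical point. By Lemma \ref{lem:dR} our class lies in $H^1_g(D)$. The duality between $H^1_g$ and $H^1_e$ \cite[\S1.2]{Ding} gives
$$\dim H^1_g(D)=\dim H^0(D)+\dim D_{\rm dR}(D)/\mathrm{Fil}^0+\dim D_{\rm cris}(D^*(1))^{\varphi=1}.$$
Here $\delta_\fQ$ is $x^{\bn+\bw\pm\bs}$ times a smooth character. The exponents are positive, so the middle term is zero. They are large, while the valuation of $\delta_\fQ(\varpi_\p)$ is constant. So the smooth character has very negative valuation at $\varpi_\p$, and the other two terms are zero.
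\end{proof}

\section{Bounding the Selmer complex}\label{sec:bound}

Fix a point $\xi\in\CX\setminus\CZ$ and a line through it, with parameter $y$. We shall prove
\begin{equation}\label{eq:line}
\ord_y\det u\le2\ord_y\Theta.
\end{equation}
We may assume that $m=\ord_y\Theta$ is finite. Put
$$k=2m+1,\qquad R'=E[y]/(y^{k+m}),\qquad R=E[y]/(y^k).$$
We specialize $\BV$, $\Psi$ and the $\kappa_S$ to $R'$. By (\ref{eq:rec}) we can choose the index $j$ so that $\ord_y\kappa_\emptyset(\gamma_\ell)\le m$. Let $\langle\ ,\ \rangle$ be the determinant pairing on $\BV$, and put $\psi=\Psi_\xi$.

\subsection{Derived classes}

\begin{lem}\label{lem:scalar}
Some $g_0\in G_{K^-}$ acts on $\BV_{R'}$ as a scalar in $\BZ_p^\times$ different from $1$.
\end{lem}
\begin{proof}
Let $\mathfrak g$ be the $\BQ_p$-Lie algebra of the image of $G_K$, and let $\mathfrak s$ be a Levi subalgebra. By (A4), the image of $\mathfrak g$ in $\mathrm{End}\,\BV_\xi$ is reductive with scalar centre. So $\mathfrak s$ acts absolutely irreducibly on $\BV_\xi$. By Nakayama's lemma it generates $\mathrm{End}_{R'}\BV_{R'}$, and its centralizer consists of scalars.

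We have $\mathfrak g=\mathfrak g^{\mathfrak s}\oplus[\mathfrak s,\mathfrak g]$. The determinant is cyclotomic, so the trace on $\mathfrak g$ is non-zero and takes values in $\BQ_p$. Hence some $g\in G_K$ acts as a scalar of infinite order in $\BZ_p^\times$. Take $g_0=g\tau g\tau$.
\end{proof}

Every class now has a unique cocycle vanishing at $g_0$, and we always use this one.

Call an auxiliary prime $\fl$ a \emph{Kolyvagin prime} if $\Fr_\fl$ acts as $\tau$ on $\BV_{R'}$. From now on $S$ consists of Kolyvagin primes. We write $S\fl$ for $S\cup\{\fl\}$, and $t_S=\prod_{\fl\in S}t_\fl$. The computation in the next proof follows \cite{Nek92}.

\begin{lem}\label{lem:derived}
We have $\kappa_S=t_Sc_S$, where $c_S$ is a limit cocycle with values in $\BV_{R'}\otimes\Psi$. For a further Kolyvagin prime $\fl$,
$$c_{S\fl}(\varphi_\fl)=0,\qquad c_{S\fl}(\gamma_\fl)=b\,\tau\,c_S(\varphi_\fl).$$
\end{lem}
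\begin{proof}
Fix $n$ and drop the subscript from $\Fr_\fl,\varphi_\fl,\gamma_\fl$. Summation over the fibres of $\CG_{S\fl}\to\CG_S$ gives a surjection $\tr:T_pA_{S\fl}\to T_pA_S$. Pull-back gives a map $\iota$ in the other direction. We have $\tr\circ\,\iota=\N\fl+1$ and $\tr P_{S\fl}=T_\fl P_S$.

Let $\Fr$ act on $A_S$ through the values of the maps. The group $G_{K_\fl}$ has trivial image in $\CG_S$, so it also acts in this way. By (S2), the values of $P_{S\fl}-\iota\Fr P_S$ lie in the kernel of reduction, which is uniquely $p$-divisible. So, given a Kummer cocycle $z$ of $P_S$, there is a Kummer cocycle $z'$ of $P_{S\fl}$ with
$$z'(\gamma)=0,\qquad z'(\varphi)=\iota\Fr z(\varphi).$$

Write $\tr z'=T_\fl z+\partial a$. Evaluating at $\varphi$ and using (S1) gives
$$(\varphi-1)a=\big((\N\fl+1)\Fr-T_\fl\big)z(\varphi)=(\varphi-1)\,\N\fl\,\Fr^{-1}z(\varphi).$$
The map $\varphi-1$ is injective on $T_pJ$, so $a=\N\fl\,\Fr^{-1}z(\varphi)$. Choose $\tilde a$ with $\tr\tilde a=a$, and put $z''=z'-\partial\tilde a$. Then
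$$\tr z''=T_\fl z,\qquad z''(\gamma)=(1-\gamma)\tilde a,\qquad z''(\varphi)=\iota\Fr z(\varphi)+(1-\varphi)\tilde a.$$

Apply $\Pi_{S\fl}$, pass to the limit and specialize to $R'$. Call the result $\kappa''$. In the limit $a_\fl=0$ and $\N\fl=-1$. Also $\varphi$ acts trivially, and $\gamma$ acts as $1+bt_\fl$. The map $\Pi_{S\fl}\circ\iota$ tends to $0$, since it is divisible by $\sum_{i=0}^{\N\fl}(1+bit_\fl)$. Finally $\Pi_{S\fl}\equiv\Pi_S\circ\tr$ modulo $t_\fl$. Hence
$$\kappa''\equiv0\pmod{t_\fl},\qquad\kappa''(\varphi)=0,\qquad\kappa''(\gamma)=bt_\fl\,\tau\kappa_S(\varphi).$$
Normalizing $\kappa''$ changes it by the coboundary of a multiple of $t_\fl$, which preserves these relations. The first relation, applied to each prime in $S$, shows that $t_S$ divides $\kappa_S$. The other two give the formulas.
\end{proof}

Let $\Sel_S$ be the $R$-module of limit cocycles $z$, with values in $\BV_R\otimes\Psi$, such that
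\begin{itemize}
\item $z$ is unramified outside $\Sigma\cup\{\ell\}\cup S$;
\item the localization of $z$ at each $\fQ|p$ maps to $0$ in $H^1(K_\fQ,D^-_R\otimes\Psi)$;
\item $\tau+1$ kills $z(\varphi_\ell)$ and $z(\gamma_\ell)$;
\item $z(\varphi_\fl)=0$ for $\fl\in S$.
\end{itemize}

Put $j_S=\ord_yc_S$. If $j_S\le m$, let $z_S$ be $y^{-j_S}c_S$ modulo $y^k$. It generates a free $R$-module, and it belongs to $\Sel_S$. The conditions away from $p$ follow from (\ref{eq:atell}) and Lemma \ref{lem:derived}. At $p$, the fibre of $D^-\otimes\Psi$ at $\xi$ has no invariants. So multiplication by $t_Sy^{j_S}$, as an injection of coefficient modules, is injective on $H^1$. The condition then follows from Proposition \ref{prop:atp}.

For a cocycle $x$ of $\BV\otimes\Psi$, put $x^\tau(g)=\tau x(\tau g\tau)$. This is a cocycle of $\BV\otimes\Psi^{-1}$.

\begin{lem}\label{lem:recip}
If $z\in\Sel_{S\fl}$ and $x\in\Sel_S$, then $\langle z(\gamma_\fl),\tau x(\varphi_\fl)\rangle=0$.
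\end{lem}
\begin{proof}
After scaling, for each $N$ and almost all $n$ the maps $z_n$ and $x_n^\tau$ are cocycles modulo $p^N$. The local invariants of their cup product sum to zero. We compute the limit of each invariant.

At a prime above $\Sigma$ the limit is the Tate pairing of the localizations. Away from $p$ it vanishes because the local cohomology does. At $p$ it vanishes because both classes come from the isotropic submodule $D^+$.

At $\fl'\in S\fl\cup\{\ell\}$ the local Galois group acts trivially on the coefficients. Conjugation by $\tau$ and by $\Fr_{\fl'}$ give the same class up to a unit. So, up to a common unit, $x^\tau$ takes the values $\tau x(\varphi_{\fl'})$ and $-\tau x(\gamma_{\fl'})$ at $\varphi_{\fl'}$ and $\gamma_{\fl'}$. The limit of the invariant is thus a unit times
$$\langle z(\gamma_{\fl'}),\tau x(\varphi_{\fl'})\rangle+\langle z(\varphi_{\fl'}),\tau x(\gamma_{\fl'})\rangle.$$
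This vanishes for $\fl'\in S$. It vanishes for $\fl'=\ell$, since all four values lie on one line. For $\fl'=\fl$ only the first term remains. All other invariants are zero.
\end{proof}

\subsection{Choice of Kolyvagin primes}

If $\psi^2=1$, then $x\mapsto x^\tau$ is an involution on classes for $\BV_\xi\otimes\psi$. We say that a class has \emph{sign} $\epsilon$ if it lies in the $\epsilon$-eigenspace.

\begin{lem}\label{lem:cheb}
Let $z,x$ be linearly independent limit cocycles with values in $\BV_\xi\otimes\psi$. There is a Kolyvagin prime $\fl$, avoiding any given ones, with $z(\varphi_\fl)\ne0$. We can also arrange that $\langle z(\varphi_\fl),x(\varphi_\fl)\rangle\ne0$, unless $\psi^2=1$ and $z,x$ have the same sign.
\end{lem}
\begin{proof}
Let $\mathcal H\subset G_K^*$ consist of the sequences whose terms act trivially on $K^-$ and on $\BV_{R'}$. The element $g_0$ is central modulo $\mathcal H$. So a cocycle $z'$ vanishing on $\mathcal H$ satisfies $(g_0-1)z'(g)=(g-1)z'(g_0)=0$, and hence is zero.

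Thus independent classes restrict to independent equivariant homomorphisms on $\mathcal H$. Since $\BV_\xi$ is absolutely irreducible, their joint image spans the corresponding power of $\BV_\xi$. Being a subgroup, the image is Zariski dense.

Given $g\in\mathcal H$, Chebotarev's theorem provides primes $\fl_n$ whose Frobenius is as close to $\tau g_n$ as we wish. We get a Kolyvagin prime with
$$z(\varphi_\fl)=z\big((\tau g)^2\big)=z(g)+\tau z^\tau(g),$$
and likewise for $x$.

If $\psi^2\ne1$, then $\BV_\xi\otimes\psi$ and $\BV_\xi\otimes\psi^{-1}$ are not isomorphic, by (A4). So $(z,x,z^\tau,x^\tau)$ has dense image in $\BV_\xi^4$, and the lemma follows.

If $\psi^2=1$, write $z=z^++z^-$ and $x=x^++x^-$. A class $z'$ of sign $\pm$ has $z'((\tau g)^2)=(1\pm\tau)z'(g)$. For independent classes these values are dense in a product of eigenlines of $\tau$. This gives the first assertion. It also shows that the pairing vanishes for all $g$ only if $z^+\otimes x^-=x^+\otimes z^-$. As $z$ and $x$ are independent, this forces them to have the same sign.
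\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

The following induction is a form of Kolyvagin's argument; compare \cite{How}.

\begin{prop}\label{prop:induct}
Suppose that $j_S\le m$. Every finitely generated submodule $N\subset\Sel_S$ containing $z_S$ satisfies $\len N\le k+2j_S$.
\end{prop}
\begin{proof}
We use induction on $j_S$. A bar denotes reduction modulo $y$.

Let $\fl$ be any new Kolyvagin prime with $\bar z_S(\varphi_\fl)\ne0$. By Lemma \ref{lem:derived}, $e=j_S-j_{S\fl}$ is non-negative and
$$z_{S\fl}(\gamma_\fl)=b\,y^e\,\tau z_S(\varphi_\fl).$$
By Lemma \ref{lem:recip}, $y^e\langle z_S(\varphi_\fl),x(\varphi_\fl)\rangle=0$ for all $x\in N$. So the image of $N$ under $x\mapsto x(\varphi_\fl)$ has length at most $k+e$. Let $N_1$ be the kernel, and put
$$N'=N_1+Rz_{S\fl}\subset\Sel_{S\fl}.$$
The elements of $N_1$ vanish at $\gamma_\fl$, so $N_1\cap Rz_{S\fl}$ has length at most $e$. Hence
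\begin{equation}\label{eq:step}
\len N'\ge\len N-2e.
\end{equation}
If $e>0$, the inductive hypothesis finishes the proof.

We may assume that $N\ne Rz_S$. The free module $Rz_S$ is a direct summand, so $N$ contains an element $y^{k-1}\bar x$ with $\bar x$ independent of $\bar z_S$. If we can choose $\fl$ with $\langle\bar z_S(\varphi_\fl),\bar x(\varphi_\fl)\rangle\ne0$, then $y^{e+k-1}=0$, so $e>0$.

By Lemma \ref{lem:cheb} the only remaining case is that $\psi^2=1$ and $\bar x,\bar z_S$ have the same sign $\epsilon$. Take any $\fl$ as above; we may assume that $e=0$. A class of sign $\epsilon$ sends $\varphi_\fl$ to the $\epsilon$-eigenline of $\tau$, and sends $\gamma_\fl$ to the other eigenline. So $N'$ contains $y^{k-1}(\bar x-\mu\bar z_S)$ for some $\mu\in E$, and $\bar x-\mu\bar z_S$ is non-zero of sign $\epsilon$.

On the other hand, $\bar z_{S\fl}(\gamma_\fl)$ is a non-zero vector of the $\epsilon$-eigenline. So $\bar z_{S\fl}$ does not have sign $\epsilon$. The case already treated therefore applies to $(S\fl,N')$, and (\ref{eq:step}) gives the bound for $N$.
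\end{proof}

We now prove (\ref{eq:line}). Put $N_0=H^1(C^\bullet\otimes R)=\ker(u\otimes R)$. Since $\xi\notin\CZ$, this module injects into $H^1(G_{K,\Sigma},\BV_R\otimes\Psi)$. Continuous cocycles vanish at $\varphi_\ell$ and $\gamma_\ell$, because both sequences tend to $1$. So $N_0\subset\Sel_\emptyset$.

We have $\ord_yz_\emptyset(\gamma_\ell)\le m-j_\emptyset$, so $N_0\cap Rz_\emptyset$ has length at most $m-j_\emptyset$. Proposition \ref{prop:induct}, applied to $N_0+Rz_\emptyset$, gives
$$\len N_0\le2j_\emptyset+(m-j_\emptyset)\le2m.$$
If $y^{d_i}$ are the elementary divisors of $u$ on the line, then $\len N_0=\sum\min(d_i,k)$. As $k>2m$, we get $\sum d_i\le2m$. This is (\ref{eq:line}).

To prove Theorem \ref{thm:B} we may assume that $\Theta\ne0$. Then $\det u\ne0$ by (\ref{eq:line}). The ring $\CO(\CX)$ is factorial; let $q$ be a prime factor of $\det u$. By Lemma \ref{lem:codim}, $q$ has a zero $\xi$ outside $\CZ$ at which no other prime factor of $\Theta\det u$ vanishes. Apply (\ref{eq:line}) to a line through $\xi$ on which $q$ is not identically zero. It shows that the multiplicity of $q$ in $\det u$ is at most its multiplicity in $\Theta^2$. \qed

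\section{Exceptional zero formula}\label{sec:final}

We prove Theorem \ref{thm:A}. By Theorem \ref{thm:B} and Proposition \ref{prop:sel}, there is a constant $C$ with
\begin{equation}\label{eq:lead}
\Theta^2=C\det\beta(\bw,\bs)+(\text{terms of degree}>2r+h).
\end{equation}
Setting $\bw=0$ gives (a) and (d).

\medskip\noindent\emph{Proof of} (b). Let $\nu=1$. By Shapiro's lemma, the fibre of $C^\bullet$ at $0$ is the sum of the Selmer complexes of $V$ and $V\otimes\eta$ over $F$. These are its eigenspaces for $\tau$, and each has Euler characteristic $0$. Since $\tau$ exchanges $\fP$ and $\bar\fP$, (\ref{eq:ext}) gives
$$\dim\widetilde H^{1,\pm}=\dim\widetilde H^{2,\pm}=r+h^\pm.$$
Each $\log_\sigma$ is odd under $\tau$, so $\beta(0,\bs)$ exchanges the signs. Its kernel therefore has dimension at least $|h^+-h^-|$.

Restrict $u$ to a line through $0$ in the subspace $\bw=0$. All $2r+h^++h^-$ elementary divisors vanish at $0$, and at least $|h^+-h^-|$ of them vanish to order $2$ or more. So $\det u$, and hence $L_p$, vanishes to order at least $2r+2\max(h^+,h^-)$ on every such line. \qed

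\medskip\noindent\emph{Proof of} (c). By (\ref{eq:lead}), $\Theta^2$ has no terms of degree less than $2r$. Let $Q(\bw,\bs)$ be its part of degree $2r$. We claim that $Q$ does not depend on $\bw$. If $h>0$, then $Q=0$. If $h=0$, it suffices to show that $\beta(\bw,0)=0$.

In that case $\widetilde H^1$ is spanned by the classes $x\in H^0(K_\fQ,D^-\otimes\nu)$ with $\fQ$ above some $\p\in J_1$. Let $l$ be the derivative of $\log\boldsymbol\alpha|_{F_\p^\times}$ in the direction $\bw$. Then $\beta(\bw,0)x$ is, up to sign, the image in $\widetilde H^2$ of
$$l\cup x\in H^1(K_\fQ,D^-\otimes\nu).$$
By (\ref{eq:CGS}) we have $e_\p\cup l\cup x=0$, so $l\cup x$ lifts to $H^1(K_\fQ,V\otimes\nu)$. Conjugation by $\tau$ shows that $H^1_f(K,V\otimes\nu^{-1})=0$. By Poitou--Tate duality the map
$$H^1(G_{K,\Sigma},V\otimes\nu)\to\bigoplus_{\fQ|p}H^1(K_\fQ,V\otimes\nu)/H^1_f$$
is therefore surjective. So $l\cup x$ comes from a global class, and its image in $\widetilde H^2$ is zero. This proves the claim.

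It follows that $Q(0,\bs)=Q(-\bs,\bs)$, which we compute by Lemma \ref{lem:improved}. Let $\p\in J_1$. In the direction $(-\bs,\bs)$ the logarithmic derivative of $\delta_\fP$ vanishes on units, so it equals $\mu_\p\ord_\p$ for some number $\mu_\p$. Applying $\CL_\p$ and using (\ref{eq:CGS}), we find
$$\mu_\p=\sum_\sigma s_\sigma\CL_{\p,\sigma}.$$
This is the linear term of $1-\varpi_\p^\bn\delta_\fP(\varpi_\p)^{-1}$. Hence
$$Q(0,\bs)=\mathscr P^2\prod_{\p\in J_1}\Big(\sum_\sigma s_\sigma\CL_{\p,\sigma}\Big)^2,$$
which is (\ref{eq:xie}). \qed

\end{document}
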